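# Ergodicity of geodesic flows on finite-volume rank one manifolds without focal points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a complete smooth manifold of finite volume, without focal points, whose curvature tensor has bounded derivatives. We prove that almost every unit vector of rank $k$ is tangent to a $k$-flat. If $M$ has rank one, we deduce that the singular set is null and that the geodesic flow is ergodic for Liouville measure. This includes all closed smooth rank one manifolds of nonpositive curvature, in every dimension.

## 1. Introduction

Throughout, $M$ is a connected, complete $C^\infty$ Riemannian manifold of dimension $n\ge2$ with the following properties.

* It has finite volume, and $\sup|\nabla^jR|<\infty$ for each $j\ge0$. Both conditions hold if $M$ is closed.
* It has *no focal points*: if $J\not\equiv0$ is a Jacobi field with $J(0)=0$, then $|J(t)|$ has positive derivative for $t>0$. This holds if the curvature is nonpositive.

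Let $X$ be the universal cover, $\pi:SM\to M$ the unit tangent bundle, $\varphi_t$ the geodesic flow, and $\mu$ the Liouville probability measure. We lift vectors to $SX$ without comment.

Let $\mathcal F(v)$ be the space of initial values of parallel Jacobi fields along $\gamma_v$. Its dimension is the *rank* of $v$. Vectors of rank one are *regular*, and the others form the *singular set*. The manifold has *rank one* if it has a regular vector.

**Theorem A.** For $\mu$-almost every $v$, the exponential map sends $\mathcal F(v)$ isometrically onto a totally geodesic flat in $X$.

**Theorem B.** If $M$ has rank one, then the singular set has measure zero and $\varphi_t$ is ergodic with respect to $\mu$. If $M$ is also closed, the flow is Bernoulli.

### Previous results

For closed rank one manifolds of nonpositive curvature, ergodicity on the regular set is due to Pesin [P], Ballmann–Brin [BB] and Burns [Bu]. Whether the singular set is null is a long-standing problem; see [BM, §6.1]. The best results known to me are the following, all for closed manifolds.

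* F. Rodriguez Hertz, J. Rodriguez Hertz and Wu [RRW] recently settled the case of nonpositively curved **surfaces**, for $C^{3+\mathrm{Lip}}$ metrics. They use Fourier analysis on the circle fibres, as did Lefeuvre [Le] for a partial result.
* In higher dimensions and nonpositive curvature, Liu and Liu [LL] proved ergodicity for **real-analytic** metrics, and for smooth metrics under extra conditions on the set where curvature degenerates.
* For surfaces without focal points, Wu, Liu and Wang [WLW], extending [Wu], proved ergodicity when the negatively curved region has finitely many components.

The paper [RRW] also announces the closed, nonpositively curved case in higher dimensions, and future work with Pesin that will treat the absence of focal points. To my knowledge these proofs have not appeared.

Theorem B proves the announced higher-dimensional statement and goes beyond it. In every dimension, it allows curvature of both signs and it allows noncompact manifolds. Theorem A was known in nonpositive curvature for vectors of minimal rank, which form an open set [BBE]. Here no openness is assumed. I do not recover the finite regularity that [RRW] obtain for surfaces.

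### Method

Burns, Masur, Matheus and Wilkinson [BMMW] study a geodesic flow whose curvature length scale $\delta$ tends to zero. Their key idea is to use $\delta$ as the unit of time and to replace the Sasaki metric by $\delta^{-2}|J|^2+|J'|^2$. The degenerate flow then satisfies uniform estimates.

We study the opposite degeneration, in which the length scale $T$ tends to infinity. On Jacobi fields with values in $\mathcal F$, the metric $T^{-2}|J|^2+|J'|^2$ is equivalent to $T^{-2}(|J(0)|^2+|J(T)|^2)$. We compare orbit segments by their endpoints. In these coordinates derivatives grow polynomially in $T$, instead of exponentially. This follows by differentiating the Riccati equation, as in [BMMW, §2].

The proof of Theorem A compares two estimates for the length over which the strip of width $y$ around a typical geodesic stays almost flat.

1. By Lebesgue density, this length exceeds every power of $1/y$ (§3).
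2. Widening the strip by a fixed factor decreases the logarithm of this length by a bounded amount on average (§5). To see this, we aim a geodesic at the obstruction to widening. Aiming preserves measure up to a constant (§4), and different time scales produce disjoint sets of geodesics.

These estimates are compatible only if the strip is exactly flat.

Infinite-order vanishing is also used in [LL], and Proposition 3.2 is an infinitesimal form of the integrability argument of [BBE]. Widening flat strips by recurrence appears in [GKT], and in the theorem of Cao–Xavier (see [CS]). The last step is a version of Hopf's argument.

## 2. Geometry without focal points

Geodesics have constant speed. Any two points of $X$ are joined by a unique geodesic. In normal coordinates on balls of fixed radius, the metric has uniform bounds of every order. We use three classical facts ([O], [E]; see [Wa, §2]).

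* **(G1)** A Jacobi field bounded on $\mathbb R$ is parallel.
* **(G2)** The distance between two distinct rays from a point of $X$ is unbounded.
* **(G3)** Two complete geodesics at bounded distance coincide or bound a flat strip. In particular, if $d(\gamma_v(t),\gamma_w(t))$ is bounded on $\mathbb R$, then $\pi w\in\exp\mathcal F(v)$.

A Jacobi field on $[a,b]$ is the sum of one vanishing at $a$ and one vanishing at $b$. Hence $|J(t)|\le|J(a)|+|J(b)|$. For geodesics $\beta_1,\beta_2$ this gives
$$d(\beta_1(t),\beta_2(t))\le d(\beta_1(a),\beta_2(a))+d(\beta_1(b),\beta_2(b)),\qquad a\le t\le b.\tag{2.1}$$

Let $v\in SX$ and $p\in X$. By (2.1) and (G2), there is a unique unit vector $w(v,p)$ at $p$ whose geodesic stays at bounded distance from $\gamma_v$ for $t\le0$. It is the limit of the terminal directions of the segments $[\gamma_v(-T),p]$. By uniqueness, the convergence is locally uniform and $w$ is jointly continuous.

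### Polar coordinates

Fix $x\in X$. Put $r=d(x,\cdot)$, $N=\nabla r$ and $U=\nabla N$. Then $U\ge0$, and $U$ is uniformly bounded on $\{r\ge1\}$. Define $\rho=\rho(x,\cdot)$ by
$$\rho\,d\mathrm{vol}=dr\,dv,$$
where $dv$ is spherical measure on $S_xX$. Thus $1/\rho$ is the determinant of the normal Jacobi tensor with initial data $(0,I)$. We have $\rho(x,p)=\rho(p,x)$ and
$$\nabla_NU=-U^2-R(\cdot,N)N,\qquad N\log\rho=-\operatorname{tr}U.\tag{2.2}$$

**Lemma 2.1.** On $\{r\ge1\}$, the derivatives of order $j$ of $N$ and $\log\rho$ are bounded by $C_jr^{C_j}$, uniformly in $x$. The same holds for the field $\gamma_v(t)\mapsto P_tE(v)$, $v\in S_xX$. Here $P_t$ is parallel transport and $E$ is a fixed smooth compactly supported section of $\pi^*TM$.

*Proof.* For a tensor $S$, commuting derivatives gives
$$\nabla_N\nabla^jS=\nabla^j\nabla_NS-U_j\nabla^jS+\cdots .$$
Here $U_j\ge0$ is the sum of the actions of $U$ on the $j$ derivative slots. The omitted terms involve only curvature and its derivatives, $\nabla^iS$ with $i<j$, and $\nabla^iN$ with $i\le j$.

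Take $S=U$. By (2.2) and $U\ge0$, the terms containing $\nabla^jU$ contribute nonpositively to $N|\nabla^jU|^2$. The remaining terms are polynomially bounded by induction. Integrating from $r=1$ bounds $\nabla^jU$. The same argument then applies to $\log\rho$ and to radially parallel fields. ∎

### The defect of a curve

The *chord* of a curve $\kappa:[a,b]\to X$ is the geodesic $\bar\kappa:[a,b]\to X$ with the same endpoints. Put
$$\operatorname{def}\kappa=\max_t d(\kappa(t),\bar\kappa(t)).$$
By (2.1), a curve within $\varepsilon$ of some geodesic has defect at most $3\varepsilon$.

**Lemma 2.2.** There are $c_0,C>0$ such that the following holds for $L\ge1$ and every smooth $\kappa:[0,1]\to X$ of speed at most $L$.

(a) If $|\nabla_t\dot\kappa|\le\delta\le c_0L^{-2}$, then $\operatorname{def}\kappa\le C\delta$.

(b) If $\operatorname{def}\kappa\le c_0L^{-2}$, then $\kappa|_{[0,2/3]}$ or $\kappa|_{[1/3,1]}$ has defect at least $c_0\operatorname{def}\kappa$.

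*Proof.* Let $\beta:[0,1]\to X$ be a geodesic of speed at most $L$. In a parallel frame, let $Y$ be the Jacobi tensor with $Y(0)=0$ and $Y'(0)=I$. Since $Y^*Y$ is nondecreasing, $\|Y(t)Y(s)^{-1}\|\le1$ for $t\le s$.

Put $H(t)=\int_t^1(Y^*Y)^{-1}$. Then $YH$ is a Jacobi tensor vanishing at $1$. The Dirichlet Green kernel of the Jacobi equation is $-Y(t)H(\max(t,s))Y(s)^*$, so its norm is at most $1$.

Suppose the curve $\exp_\beta u$ has speed $O(L)$ and acceleration at most $\delta\le1$, where $|u|\le\varepsilon$ is small. Comparing it with $\beta$ on parameter intervals of length comparable to $1/L$ gives $|u'|\le C(L\varepsilon+\delta)$. Taylor expansion gives $|u''+R(u,\dot\beta)\dot\beta|\le C(\delta+L^2\varepsilon^2)$. If $J$ is the Jacobi field with the same boundary values as $u$, then
$$|u-J|\le C(\delta+L^2\varepsilon^2).\tag{2.3}$$

(a) The defect $\varepsilon(s)$ of $\kappa|_{[0,s]}$ is continuous and vanishes at $s=0$. While it is small, it satisfies $\varepsilon(s)\le C(\delta+L^2\varepsilon(s)^2)$. Hence it never exceeds $2C\delta$.

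(b) Write $\kappa=\exp_{\bar\kappa}u$ and $\varepsilon=\operatorname{def}\kappa$. Let $\varepsilon_1$ be the larger of the two defects. Put $\varepsilon_2=\varepsilon_1+L^2\varepsilon^2$, $a=1/3$ and $b=2/3$. Applying (2.3) to the two shorter chords shows that, on each of $[0,b]$ and $[a,1]$, the field $u$ is within $C\varepsilon_2$ of the Jacobi field with the same boundary values. Therefore $(I-S)u(a)=O(\varepsilon_2)$, where
$$S=\big[Y(a)Y(b)^{-1}\big]\big[(YH)(b)\,(YH)(a)^{-1}\big]=Y(a)H(b)H(a)^{-1}Y(a)^{-1}.$$
Both brackets have norm at most $1$. Also $H(a)\ge2H(b)$, so the eigenvalues of $S$ lie in $(0,1/2]$. Thus $\det(I-S)\ge2^{-n}$, and $(I-S)^{-1}$ is bounded.

It follows that $u(a)$, then $u(b)$, and then all of $u$ are $O(\varepsilon_2)$. So $\varepsilon\le C(\varepsilon_1+L^2\varepsilon^2)$, which proves (b). ∎

## 3. Vectors of a fixed rank

Fix $k\ge1$, put $m=k-1$, and let $\Lambda$ be the invariant set of vectors of rank $k$.

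### Local set-up

Let $v_0\in\Lambda$. For large $\ell$, the nonnegative operator
$$\int_{-\ell}^{\ell}\big(P_t^{-1}R(\cdot,\dot\gamma_v)\dot\gamma_vP_t\big)^2\,dt$$
has kernel $\mathcal F(v_0)$ at $v=v_0$. On a neighbourhood $\mathcal U$ of $v_0$, its $k$ lowest eigenvalues define a smooth bundle $\mathcal E(v)\supset\mathcal F(v)$. So the rank is at most $k$ on $\mathcal U$, and $\mathcal E=\mathcal F$ on $\Lambda\cap\mathcal U$. In particular the regular set is open, $\Lambda$ is locally compact, and $\mathcal F$ is continuous on $\Lambda$. Let $\Pi$ denote orthogonal projection onto $\mathcal E$.

The splitting $\mathcal F\oplus\mathcal F^\perp$ along a geodesic is parallel and splits the Jacobi equation. After increasing $\ell$, there is a compact neighbourhood $K$ of $v_0$ in $\Lambda\cap\mathcal U$ such that
$$|J(0)|\le\tfrac1{100}\max|J(\pm\ell)|\tag{3.1}$$
for all $v\in K$ and all Jacobi fields $J\perp\mathcal F$ along $\gamma_v$. Indeed, at $v_0$ this holds with any prescribed positive constant once $\ell$ is large. Otherwise a limit would be a nonzero bounded Jacobi field orthogonal to $\mathcal F$, contrary to (G1). The inequality extends to nearby vectors by continuity.

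Countably many such sets $K$ cover $\Lambda$. Fix one, taken small. Choose smooth compactly supported sections $E_1,\dots,E_m$ of $\pi^*TM$ that form an orthonormal basis of $\mathcal E(v)\cap v^\perp$ near $K$. Write $a\cdot E=\sum a_iE_i$, and arrange that $|a\cdot E|\le|a|$ everywhere.

A time $t$ is *good* for $v$ if $\varphi_tv\in K$. A compact set $K_1\subset K$ is *uniform* if the forward and backward frequencies of good times converge uniformly on $K_1$, to limits bounded away from zero. By the theorems of Birkhoff and Egorov, every positive-measure subset of $K$ contains a uniform set of positive measure. For fixed $\eta>0$, large $T$ and $v\in K_1$, each subinterval of $[-4T,4T]$ of length $\eta T$ contains a set of good times of measure at least $cT$.

Constants $c,C>0$ may depend on $M$, $K$ and the subsets of $K$ that we fix. They do not depend on $v$, or on the parameters $T,y,\varepsilon,A$ below.

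**Lemma 3.1.** Let $u\ge0$ be continuous on a compact interval $I$. Suppose that
$$u(t)\le u(a)+u(b)+\varepsilon\qquad(a\le t\le b),\tag{3.2}$$
$$u(t)\le\tfrac14\max u(t\pm\ell)+2\varepsilon\qquad(t\text{ good},\ t\pm\ell\in I).\tag{3.3}$$
Let $I_0\subset I$ be an interval with $j$ good times on each side of it. Suppose that those on each side are at distance at least $\ell$ from one another and from $\partial I$. Then $\max_{I_0}u\le2^{-j}\max_Iu+10\varepsilon$.

*Proof.* Pair the good times to form nested intervals $I_0\subset I_1\subset\dots\subset I_j\subset I_{j+1}=I$. The hypotheses give $\max_{I_i}u\le\frac12\max_{I_{i+1}}u+5\varepsilon$ for $1\le i\le j$. ∎

Apply this to $u=|J|$, and use Birkhoff's theorem for $\varphi_1$. We obtain:

**(E)** For almost every $v\in K$, a Jacobi field $J\perp\mathcal F$ vanishes identically if it grows subexponentially along the good integer times in both directions.

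### Flatness to infinite order

For $v\in\Lambda$, identify $\mathcal F(v)$ with $\mathbb R\times(\mathcal F(v)\cap v^\perp)$. Let $B_y$ be the closed $y$-ball in the second factor. Define
$$\sigma_v(t,e)=\exp_{\gamma_v(t)}(P_te).$$

**Proposition 3.2.** For almost every $v\in\Lambda$, we have $R(a,b)c=0$ for all $a,b,c\in\mathcal F(\varphi_tv)$ and all $t$. Moreover,
$$|\nabla d\sigma_v(t,e)|\le C_\nu|e|^\nu\qquad(t\in\mathbb R,\ |e|\le1,\ \nu\ge1),$$
where $C_\nu$ depends only on $M$ and $\nu$.

*Proof.* A smooth function vanishing on a measurable set vanishes to infinite order at each density point of that set. So smooth identities that hold almost everywhere on $K$ may be differentiated almost everywhere on $K$.

*Step 1: involutivity.* Denote horizontal and vertical lifts by superscripts $\mathsf h$ and $\mathsf v$. On $\mathcal U$, consider the distribution
$$\mathcal D(v)=\{a^{\mathsf h}+b^{\mathsf v}:a\in\mathcal E(v),\ b\in\mathcal E(v)\cap v^\perp\}.$$
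On $K\cap\varphi_{-j}K$, the map $d\varphi_j$ preserves $\mathcal D$ and has norm $O(1+|j|)$ on it. At density points of this set, $\mathcal D$ and $\varphi_j^*\mathcal D$ have the same 1-jet. There $d\varphi_j$ intertwines the bracket tensors $\mathcal D\times\mathcal D\to TSM/\mathcal D$.

A value of the bracket tensor at a typical $v\in K$ is thus represented by a Jacobi field $J\perp\mathcal F$ with $|J(j)|=O(1+j^2)$ at good integer times. By (E), the tensor vanishes almost everywhere on $K$.

For sections $a,b$ of $\mathcal E$ with $b\perp v$, we have
$$[a^{\mathsf h},b^{\mathsf v}]=(\nabla_{a^{\mathsf h}}b)^{\mathsf v}-(\nabla_{b^{\mathsf v}}a)^{\mathsf h}.$$
Also $\nabla_{a^{\mathsf h}}v=0$. Hence
$$\nabla_\xi\Pi=0\quad\text{for all }\xi\in\mathcal D,\text{ almost everywhere on }K.\tag{3.4}$$

*Step 2: curvature.* For sections $a$ of $\mathcal E$, we have $R(a,v)v=0$ on $K$. Differentiate along $b^{\mathsf v}\in\mathcal D$ and use (3.4). This gives $R(a,b)v+R(a,v)b=0$ for $a,b\in\mathcal E$. Differentiating again gives $R(a,b)b=0$. By polarization and the Bianchi identity, $R(a,b)c=0$ for $a,b,c\in\mathcal E$, almost everywhere on $K$.

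*Step 3: transport away from the geodesic.* At almost every $v\in K$, both (3.4) and the last identity hold to infinite order. Take $e\in\mathcal F(v)$. Transport $v$ and $\mathcal F(v)$ in parallel along $\exp(se)$, obtaining $v_s$ and $\mathcal F_s$.

Let $\Delta(s)$ be $\Pi(v_s)$ minus the projection onto $\mathcal F_s$. The velocity of $\exp(se)$ lies in $\mathcal F_s$, so it is within $C|\Delta|$ of $\mathcal E(v_s)$. Thus $|\nabla_s\Delta|\le C|\Delta|+O(|s|^\nu)$ for every $\nu$. By Gronwall's inequality, $\Delta=O(|s|^\nu)$. Hence $R$ restricted to $\mathcal F_s$ vanishes to infinite order at $s=0$.

This conclusion, for all $e$, is a closed condition on the $k$-plane $\mathcal F(v)$. It holds almost everywhere on $\Lambda$. By Fubini's theorem and continuity, for almost every $v\in\Lambda$ it holds for all the planes $\mathcal F(\varphi_tv)$.

*Step 4: the strip.* For such $v$, take a parallel orthonormal frame $f_0=\dot\gamma_v,f_1,\dots,f_m$ of $\mathcal F$. Extend it in parallel along the geodesics $s\mapsto\sigma_v(t,se)$. Call a field *negligible* if it vanishes to infinite order on $\{e=0\}$.

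By Step 3, $R(f_i,f_j)f_l$ is negligible. So $f_0$ and $sf_i$ solve the Jacobi equation along these geodesics up to negligible errors. Hence $\partial_i\sigma_v-f_i$ is negligible for $0\le i\le m$. Integrating $\nabla_s\nabla_if_j=R(\partial_s,\partial_i)f_j$ from $s=0$ shows that $\nabla_if_j$ is negligible. Therefore $\nabla d\sigma_v$ is negligible. Taylor's theorem and the curvature bounds give uniform constants. ∎

The vectors satisfying Proposition 3.2 form a relatively closed, invariant, full-measure subset of $\Lambda$. Replace $\Lambda$ and $K$ by their intersections with it. For $k=1$ nothing changes.

For an interval $I$, define
$$\alpha_v(I,y)=\sup\{\operatorname{def}(\sigma_v\circ\lambda):\lambda\text{ an affinely parametrized segment in }I\times B_y\}.$$
Proposition 3.2 and Lemma 2.2(a) give the first of our two estimates. For any $A,\nu\ge1$ and all sufficiently small $y$,
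$$\alpha_v([-T,T],y)<T^{-A}\qquad(v\in\Lambda,\ 1\le T\le y^{-\nu}).\tag{3.5}$$

### Nearby geodesics approach the strip

Fix a sufficiently small $y_0>0$, depending only on $M$ and the local set-up. We may assume that each $\sigma_v$ is $1.1$-bi-Lipschitz on $\mathbb R\times B_{2y_0}$. For nearby points this holds because $d\sigma_v$ is isometric on the axis. For distant points it follows from the triangle inequality.

**Lemma 3.3.** Let $v\in\Lambda$, $y\le y_0$ and $\alpha_v(I,y)\le\varepsilon$, with $I$ closed. Let $\beta$ be a geodesic, defined on a subinterval of $I$, with $d(\beta(t),\gamma_v(t))\le y/10$. Then
$$u(t)=d\big(\beta(t),\sigma_v(I\times B_y)\big)$$
satisfies (3.2) and (3.3).

*Proof.* Let $\sigma_v(z_t)$ be a point of the strip nearest to $\beta(t)$. The chord joining $\sigma_v(z_a)$ to $\sigma_v(z_b)$ stays within $\varepsilon$ of the strip. So (2.1) gives (3.2).

For (3.3), shift time so that $t=0$ and $v\in K$. Put $u_*=\max u(\pm\ell)\le y/10$. We have $|z_{\pm\ell}-(\pm\ell,0)|\le y/4$. Thus the midpoint $z$ of $z_{-\ell}$ and $z_\ell$ satisfies $|z|\le y/4$. The chord $\bar\beta:[-\ell,\ell]\to X$ joining $\sigma_v(z_{\pm\ell})$ satisfies $d(\bar\beta(0),\sigma_v(z))\le\varepsilon$.

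Deform $\bar\beta$ to $\beta$ through geodesics, moving the endpoints along shortest paths. The variation fields have size at most $u_*$ at $\pm\ell$. All these geodesics are $O(y_0)$-close to $\gamma_v$. By (3.1) and compactness of $K$, in normal coordinates at $\pi v$ we get
$$\beta(0)-\bar\beta(0)=a+b,\qquad a\in\mathcal F(v),\quad|a|\le3u_*,\quad|b|\le u_*/50.$$
Now $z+a\in I\times B_y$, and $\sigma_v(z+a)=\sigma_v(z)+a+O(y_0|a|)$ in these coordinates. Hence $u(0)\le u_*/4+2\varepsilon$. ∎

## 4. Aiming inside an almost flat strip

For $v\in K\cap\varphi_{-T}K$ and $a\in\mathbb R^m$, let $\Phi_{T,a}(v)$ be the unit vector at $\pi v$ pointing, in $X$, to $\exp(a\cdot E(\varphi_Tv))$.

**Proposition 4.1.** There are $A_0\ge3$ and $c>0$ such that the following holds for large $T$ and all $y\le y_0$. Let $G\subset K\cap\varphi_{-T}K$ be compact, with $\alpha_v([0,T],y)\le T^{-A_0}$ for all $v\in G$.

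(a) For all $v\in G$ outside a set of measure at most $1/T$,
$$\rho(\pi v,\sigma_v(T,e))\ge c\,\rho(\pi v,\gamma_v(T))\qquad\text{for every }e\in B_y.$$

(b) If $|a|\le y$, then $\mu(\Phi_{T,a}G)\ge c\,\mu(G)-1/T$.

*Proof.* We work in one fibre, with $G_x=G\cap S_xX$, and then integrate over $x\in M$. Put $\varepsilon=T^{-A_0}$. The exponents $C$ below do not depend on $A_0$.

Fix $\theta\in\mathbb R^m$ with $|\theta|\le y/T$, and put $\lambda=\sqrt{1+|\theta|^2}$. For $v\in S_xX$, set $W(\gamma_v(t))=tP_t(\theta\cdot E(v))$. On $\{3/2\le r\le T+1\}$, define
$$\Psi=\exp W,\qquad Z=d\Psi(N)-\lambda\,N\circ\Psi,\qquad h=\frac{\rho\circ\Psi}{\rho}\det d\Psi .$$
We have $|W|\le2y_0$. By Lemma 2.1, $d\Psi$ and $Z$ have $C^2$ norm at most $T^C$.

*Step 1: $h$ is almost constant along most rays.* For $v\in G_x$, the curve
$$\Psi(\gamma_v(t))=\sigma_v(t,t\,\theta\cdot E(v)),\qquad0\le t\le T,$$
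has bounded acceleration and initial speed $\lambda$. It is within $\varepsilon$ of a geodesic issuing from $x$. By interpolation, the two velocities differ by $O(\sqrt\varepsilon)$. Thus $|Z|\le C\sqrt\varepsilon$ on
$$\mathcal C=\{\gamma_v(t):v\in G_x,\ 2\le t\le T\}.$$

Differentiate the definition of $Z$ and use the symmetry of $\nabla d\Psi$. This gives
$$\nabla_Nd\Psi=\lambda\,(U\circ\Psi)\,d\Psi-d\Psi\,U+\nabla Z.$$
When we compute $Nh$ using (2.2), the trace terms cancel. What remains is
$$Nh=\frac{\rho\circ\Psi}{\rho}\Big(\det d\Psi\,\langle Z,(\nabla\log\rho)\circ\Psi\rangle+\operatorname{tr}\big(\operatorname{adj}(d\Psi)\nabla Z\big)\Big),$$
where $\operatorname{adj}$ is the adjugate. Therefore
$$\int_{G_x}|h(\gamma_v(T))-h(\gamma_v(2))|\,dv\le T^C\int_{\mathcal C}(\rho\circ\Psi)(|Z|+|\nabla Z|)\,d\mathrm{vol}.\tag{4.1}$$

We use an elementary inequality. If $|f''|\le L$ on an interval of length at most $1$, and $0<\delta\le1\le L$, then
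$$\int_{\{|f|\le\delta\}}|f'|\le C\sqrt{L\delta}.$$
To prove it, cut the interval into pieces of length $\sqrt{\delta/L}$. On a piece containing a zero of $f'$, we have $|f'|\le\sqrt{L\delta}$. On any other piece $f$ is monotone, so that piece contributes at most $2\delta$.

Cover $\{2\le r\le T\}$ by balls of radius $1/4$ centred in it, such that the concentric unit balls have bounded overlap. On each ball, apply the inequality along coordinate lines to the components of $Z$. The integral of $|Z|+|\nabla Z|$ over the part of $\mathcal C$ in that ball is then at most $T^C\varepsilon^{1/4}$.

Since $\log\rho$ is $T^C$-Lipschitz, the supremum of $\rho\circ\Psi$ on the ball is at most $T^C$ times the integral of $\rho$ over the concentric unit ball. Also $\int_{r\le T+1}\rho\,d\mathrm{vol}\le CT$. So (4.1) is at most $T^C\varepsilon^{1/4}$.

Finally, $h=1+O(|\theta|)$ on $\{r=2\}$. Hence $h(\gamma_v(T))\ge1/2$ outside a subset of $G_x$ of measure $T^C\varepsilon^{1/4}$.

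*Step 2: $|d\Psi|\le C$ at $\gamma_v(T)$, for almost every $v\in G_x$.* Since $\nabla_NW=W/r$, it suffices to bound derivatives tangent to the sphere. Vary $v$ in $S_xX$, with Jacobi field $J$ satisfying $J(0)=0$ and $|J(T)|=1$. Then $|J|\le1$ on $[0,T]$, so $J'(0)$ and $J'(T)$ are bounded. Let $V(t)$ be the covariant derivative of $P_t(\theta\cdot E)$ in this variation.

For a parallel field $f$ in $\mathcal F$, Proposition 3.2 gives
$$\langle V,f\rangle'=\langle R(\dot\gamma_v,J)P_t(\theta\cdot E),f\rangle=\langle R(P_t(\theta\cdot E),f)\dot\gamma_v,J\rangle=0.$$
So the $\mathcal F$-component of $V(T)$ is $O(|\theta|)$.

The identity $(I-\Pi(\varphi_Tv))P_T(\theta\cdot E(v))=0$ holds on $G_x$. Differentiating it at a density point shows that the other component of $V(T)$ is also $O(|\theta|)$. Thus $|\nabla W|\le CT|\theta|\le C$, as required.

*Step 3: proof of (a).* Steps 1 and 2 give the inequality in (a) for $e=T\theta\cdot E(v)$, outside a set of measure $T^C\varepsilon^{1/4}$. Apply this to a net of values of $\theta$ with polynomially small mesh and polynomial cardinality. Since $\log\rho$ is $T^C$-Lipschitz, the inequality extends to all $e\in B_y$, with $c$ halved. The total exceptional measure is $T^C\varepsilon^{1/4}$. This is at most $1/T$ if $A_0$ is large.

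*Step 4: proof of (b).* Identify $S_xX$ with the sphere $\{r=T\}$. Then $dv$ becomes $\rho$ times area. The map $\Phi_{T,a}$ becomes $p\mapsto\exp_p(a\cdot E(N(p)))$, followed by radial projection onto the sphere.

Since $U$ is bounded, the sphere has bounded second fundamental form, and this map is $O(y_0)$-close to the identity in $C^1$, uniformly in $T$. It is therefore injective, with area Jacobian at least $1/2$. By (2.2), radial projection changes $\rho$ by a bounded factor. Now (a) gives (b). ∎

## 5. Counting time scales

Put $\eta=10^{-3}$. Fix a uniform set $K_1\subset K$ and an exponent $A\ge A_0$. Let $\operatorname{Bad}(y,T)$ be the compact set of $v\in K_1$ such that
$$\alpha_v([0,4T],y)\le(8T)^{-A},\qquad\alpha_v([T,3T],(1+\eta)y)\ge T^{-A}.$$

**Proposition 5.1.** If $A$ is large enough, then
$$\sup_{0<y\le y_0}\ \sum_{j\ge0}\mu\big(\operatorname{Bad}(y,2^j)\big)<\infty.$$

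*Proof.* By (3.5), if $y$ is small then $\operatorname{Bad}(y,T)$ is empty for $1\le T\le1/y$. So it suffices to sum over dyadic $T\ge\max(T_0,1/y)$, where $T_0$ is large and may depend on $A$. Write $\varepsilon=(8T)^{-A}$. Then $\varepsilon\le y/T^2$.

*Step 1: a short obstruction.* Let $v\in\operatorname{Bad}(y,T)$. By continuity, some segment in $[T,3T]\times B_{(1+\eta)y}$ has image of defect exactly $T^{-A}$. Apply Lemma 2.2(b) a fixed number of times. We obtain a subsegment $\lambda$ whose $t$-projection has length at most $\eta T$, whose $e$-projection has length at most $\eta y$, and which satisfies
$$\operatorname{def}(\sigma_v\circ\lambda)\ge c_1T^{-A}.\tag{5.1}$$
The constant $c_1$ does not depend on $A$. Call any such segment an *obstruction*, and denote its initial point by $(t_*,e_*)$.

*Step 2: aiming at it.* Call $(\tau,a)\in[T,4T]\times\{|a|\le y\}$ *admissible* for $v$ if $\tau$ is good and, for some obstruction,
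$$2\eta T\le\tau-t_*\le3\eta T,\qquad|e-e_*|\le2\eta y,\qquad\text{where }P_\tau e=a\cdot E(\varphi_\tau v).$$
This is a closed condition. Since $K_1$ is uniform, for each $v\in\operatorname{Bad}(y,T)$ the admissible pairs fill at least a fixed proportion of the parameter set.

By Fubini's theorem, one pair $(\tau,a)$ is admissible for all $v$ in a compact set $G_T\subset\operatorname{Bad}(y,T)$ of measure at least $c\,\mu(\operatorname{Bad}(y,T))$. Put $W_T=\Phi_{\tau,a}G_T$. Proposition 4.1 gives
$$\mu(W_T)\ge c\,\mu(\operatorname{Bad}(y,T))-1/T.$$

We will show that
$$W_T\cap W_{T'}=\emptyset\qquad\text{if }T'\ge4T/\eta.\tag{5.2}$$
The sets $W_T$ then have bounded overlap as $T$ runs over the dyadic numbers, and summing proves the proposition.

*Step 3: a common vector forces two strips to be close.* Suppose $w$ is the image of both $v\in G_T$ and $v'\in G_{T'}$. Lift the three vectors to the same point $x$. Write $\sigma=\sigma_v$ and $\sigma'=\sigma_{v'}$. Let $\lambda,t_*,e_*,\tau,e$ be the data for $v$.

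Since $P_\tau e\perp N$ and $U$ is bounded, $d(x,\sigma(\tau,e))=\tau+O(y^2)$. Hence
$$d\big(\gamma_w(t),\sigma(t,te/\tau)\big)\le\varepsilon+Cy^2\le\eta y\qquad(0\le t\le\tau).$$
The same estimate for $v'$, together with $T'\ge4T/\eta$, gives
$$d(\gamma_w(t),\gamma_{v'}(t))\le2\eta y\qquad(0\le t\le4T).$$

Put
$$I=[t_*-2\eta T,t_*+2\eta T],\quad I_0=[t_*-\eta T,t_*+\eta T],\quad D=\{f\in B_y:|f-e_*|\le4\eta y\}.$$
For $(t,f)\in I\times D$ we have $|f-te/\tau|\le11\eta y$. Therefore
$$d(\sigma(t,f),\gamma_{v'}(t))\le16\eta y.$$

For fixed $f\in D$, the curve $\sigma(\cdot,f)|_I$ is within $\varepsilon$ of its chord. Apply Lemma 3.3 to this chord and to $v'$, noting that $\alpha_{v'}([0,4T'],y)\le\varepsilon$. Since $v'\in K_1$, Lemma 3.1 applies with $j\ge cT$. Also $2^{-cT}\le\varepsilon$ for $T\ge T_0$.

We obtain a map $\psi$ from $Q=I_0\times D$ to $[0,4T']\times B_y$ such that
$$d(\sigma(z),\sigma'(\psi z))\le C\varepsilon,\qquad|\psi(t,f)-(t,0)|\le20\eta y.\tag{5.3}$$

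*Step 4: $\psi$ is almost affine.* On these domains, both $\sigma$ and $\sigma'$ send segments to curves of defect at most $\varepsilon$. By (2.1), (5.3) and the bi-Lipschitz bound for $\sigma'$,
$$|\psi((1-s)z+sz')-(1-s)\psi(z)-s\psi(z')|\le C\varepsilon\qquad(z,z'\in Q,\ 0\le s\le1).$$

We use a standard argument of Hyers–Ulam type. Let $\Delta$ be a simplex of maximal volume in the convex body $Q$. Let $L$ be the affine map that agrees with $\psi$ at its vertices. Induction on faces gives $|\psi-L|\le C\varepsilon$ on $\Delta$.

By maximality, the barycentric coordinates of points of $Q$ lie in $[-1,1]$. So contraction by $1/(k+2)$ towards the barycentre maps $Q$ into $\Delta$. One more use of the displayed inequality gives $|\psi-L|\le C\varepsilon$ on $Q$.

*Step 5: the obstruction disappears.* Let $z=(t,f)$ lie on $\lambda$. The points $z_i=(t,(1-i\eta)f)$, $i=1,2$, lie in $Q$, and $z=2z_1-z_2$. So $Lz_1$, $Lz_2$ and $Lz$ are within $100\eta y$ of $(t,0)$. In particular they lie in $[0,4T']\times B_y$.

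By the definition of $\sigma$, the point $\sigma(z_1)$ is exactly the midpoint of $\sigma(z_2)$ and $\sigma(z)$. The point $\sigma'(Lz_1)$ is within $\varepsilon$ of the midpoint of $\sigma'(Lz_2)$ and $\sigma'(Lz)$. For short geodesic segments, one endpoint is a uniformly Lipschitz function of the other endpoint and the midpoint. Hence
$$d(\sigma(z),\sigma'(Lz))\le C\varepsilon .$$

Thus $\sigma\circ\lambda$ is within $C\varepsilon$ of $\sigma'\circ L\circ\lambda$, which has defect at most $\varepsilon$. It follows that
$$\operatorname{def}(\sigma\circ\lambda)\le C_18^{-A}T^{-A},$$
with $C_1$ independent of $A$. This contradicts (5.1) once $8^A>C_1/c_1$, and (5.2) follows. ∎

Define the *width* of $v\in\Lambda$ by
$$\omega(v)=\sup\{y:\alpha_v(\mathbb R,y)=0\}\in[0,\infty].$$
It is measurable and flow-invariant. On $\{|e|<\omega(v)\}$ we have $\nabla d\sigma_v=0$, so $\sigma_v$ is a totally geodesic isometric embedding there.

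**Proposition 5.2.** We have $\omega\ge y_0$ almost everywhere on $K$.

*Proof.* Otherwise, choose a uniform set $K_1\subset\{\omega<y_0\}$ of positive measure, and choose $A$ as in Proposition 5.1. Put
$$n_y(v)=\#\{j\ge0:\alpha_v([-2^j,2^j],y)\le2^{-Aj}\}.$$
The integers counted form an initial segment of $\{0,1,2,\dots\}$, and $n_{y_0}<\infty$ on $K_1$.

By the theorems of Birkhoff and Egorov, there is a positive-measure set $K_2\subset K_1$ on which $n_{y_0}$ is bounded and, for all large $T$,
$$|\{t\in[3T/2,5T/2]:\varphi_{-t}v\in K_1\}|\ge cT\qquad(v\in K_2).$$

Let $T=2^j$ be large. Suppose that $v\in K_2$ and
$$n_{(1+\eta)y}(v)<j<n_y(v)-3.\tag{5.4}$$
Then $\alpha_v([-8T,8T],y)\le(8T)^{-A}$ and $\alpha_v([-T/2,T/2],(1+\eta)y)>T^{-A}$. So $\varphi_{-t}v\in\operatorname{Bad}(y,T)$ for each of the times $t$ above. By invariance of $\mu$, the set of $v\in K_2$ satisfying (5.4) has measure at most $C\mu(\operatorname{Bad}(y,2^j))$.

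Summing over $j$ gives a constant $C'$, independent of $y$, such that
$$\int_{K_2}n_y\,d\mu\le\int_{K_2}n_{(1+\eta)y}\,d\mu+C'.$$
For $y=(1+\eta)^{-i}y_0$, it follows that $\int_{K_2}n_y\,d\mu=O(i)$. But by (3.5), $n_y/\log(1/y)\to\infty$ uniformly as $y\to0$. This is a contradiction. ∎

## 6. From strips to complete flats

Let $K_1\subset K$ be a uniform set on which $\omega\ge y_0$.

**Lemma 6.1.** There is $y_1\in(0,y_0/20]$, equal to $y_0/20$ if $k=1$, with the following property. Let $v\in K_1$, let $T$ be large, and put $x=\gamma_v(-T)$. Let $\beta:[-T,0]\to X$ be the geodesic from $x$ to a point $p$ with $d(p,\pi v)\le2y_1$.

(a) There is a geodesic $\bar\beta$ in $\sigma_v(\mathbb R\times B_{y_0})$ with $\bar\beta(-T)=x$ and $d(\beta(t),\bar\beta(t))\le Ce^{ct}$ on $[-T,0]$.

(b) For some $f\in B_{y_0}$, the ratio $\rho(x,p)/\rho(x,\sigma_v(0,f))$ lies in $[C^{-1},C]$.

The same statements hold with time reversed.

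*Proof.* (a) By (2.1), Lemma 3.3 applies with $y=y_0$ and $\varepsilon=0$. Since $u(-T)=0$, inequality (3.2) shows that $u$ is nondecreasing. Then (3.3) and uniformity give $u(t)\le Cy_1e^{ct}$.

Divide $[-T,0]$ at equally spaced times $t_i$, with $t_0=-T$ and step in $[1/2,1]$. Let $\sigma_v(z_i)$ be a point of the strip nearest to $\beta(t_i)$. The strip is flat and convex, so (2.1) gives
$$|z_{i+1}-2z_i+z_{i-1}|\le Cy_1e^{ct_i}.$$
Summing twice shows that $z_i$ is within $Cy_1e^{ct_i}$ of the affine sequence through $z_0,z_1$. That sequence stays in $\mathbb R\times B_{y_0/2}$ if $y_1$ is small, and does so automatically if $k=1$. It defines $\bar\beta$. Inequality (2.1) gives the estimate at intermediate times.

(b) The velocities of $\beta$ and $\bar\beta$ also differ by $O(e^{ct})$. So do parallel frames along them that agree at $x$. In these frames, the Jacobi operators $R_1,R_2$ differ by $O(e^{ct})$.

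Let $Y_1,Y_2$ be the Jacobi tensors with data $(0,I)$ at time $-T$, and put $U_i=Y_i'Y_i^{-1}\ge0$. The difference $V=U_1-U_2$ tends to $0$ at $-T$ and satisfies
$$V'=-U_1V-VU_2-(R_1-R_2).$$
Hence $|V(t)|\le Ce^{ct}$. Integrating its trace shows that $\det Y_1(0)$ and $\det Y_2(0)$ are comparable. So $\rho(x,p)$ and $\rho(x,\bar\beta(0))$ are comparable.

The ray from $x$ through $\bar\beta(0)$ meets $\sigma_v(\{0\}\times B_{y_0})$ at bounded distance from $\bar\beta(0)$. Now use (2.2). ∎

**Lemma 6.2.** Let $\Omega\subset\Lambda$ be an invariant Borel set. For almost every $v\in\Omega\cap K_1$, we have $w(v,p)\in\overline\Omega$ whenever $d(p,\pi v)\le y_1$.

*Proof.* Suppose not. Then there are $\delta>0$ and a compact set $G\subset\Omega\cap K_1$ of positive measure with this property: each $v\in G$ has a point $p_v$ within $y_1$ of $\pi v$ such that $d(w(v,p_v),\Omega)>3\delta$.

Let $W_T$ be the set of vectors whose first exit time from the $\delta$-neighbourhood of $\Omega$ is finite and at least $\sqrt T$. These sets decrease to the empty set, so $\mu(W_T)\to0$.

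By the mean ergodic theorem, there are arbitrarily large $T$ with $\mu(G\cap\varphi_{-T}G)\ge\mu(G)^2/2$. The conclusion of Proposition 4.1(a), with $y=y_0$, holds on a subset $G'\subset G\cap\varphi_{-T}G$ of measure at least $\mu(G)^2/4$.

Take $v'\in G'$, and put $x=\pi v'$, $v=\varphi_Tv'$ and $q=\pi v$. Let $p\in B(p_v,\delta')$, where $\delta'\le y_1$ is small and independent of $T$. For large $T$, the segment $[x,p]$ has three properties.

* Its terminal direction is within $\delta$ of $w(v,p_v)$.
* By Lemma 6.1(a), it stays within $O(T^{-1/2})$ of $\gamma_{v'}$ up to time $2\sqrt T$.
* By Lemma 6.1(b) and the choice of $G'$, we have $\rho(x,p)\ge c\,\rho(x,q)$.

The first two properties put its initial direction in $W_T$. Let
$$\mathcal W=\{\gamma_w(t):w\in W_T\cap S_xX,\ |t-T|\le1\}.$$
The third property gives
$$\int_{\mathcal W\cap B(q,1)}\rho\,d\mathrm{vol}\ge c\,\rho(x,q),$$
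with $c$ independent of $T$.

Integrate this over $q=\gamma_{v'}(T)$, $v'\in G'\cap S_xX$, with respect to area. The sphere $\{r=T\}$ meets every unit ball in bounded area, because $U$ is bounded. So the spherical measure of $W_T\cap S_xX$ is at least $c$ times that of $G'\cap S_xX$. Hence $\mu(W_T)\ge c\,\mu(G)^2$, a contradiction. ∎

**Proof of Theorem A.** We may assume $k\ge2$. It suffices to show that $\omega=\infty$ almost everywhere on $K$.

Otherwise, Proposition 5.2 gives a uniform set $K_1$ of positive measure on which $y_0\le\omega<\infty$. Take $y_1$ from Lemma 6.1. Choose $b\ge y_0$ so that
$$\Omega=\{v\in\Lambda:b\le\omega(v)<b+y_1\}$$
meets $K_1$ in positive measure. Let $v\in\Omega\cap K_1$ satisfy the conclusion of Lemma 6.2.

For $|e|=y_1$, the vector $v_e=\partial_t\sigma_v(0,e)$ equals $w(v,\sigma_v(0,e))$. It therefore lies in $\overline\Omega$. Taking limits of strips, we see that $\gamma_{v_e}$ is the axis of a totally geodesic flat $k$-dimensional strip of radius $b$.

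At $\pi v_e$, the tangent spaces of this strip and of the strip of $v$ both lie in $\mathcal F(v_e)$. Since $y_0$ is small, $v_e\in\mathcal U$, so $\dim\mathcal F(v_e)\le k$. The two tangent spaces are therefore equal.

As $y_1<b$, the new strip contains $\gamma_v$ in its interior and is tangent to $\mathcal F$ along it. By convexity, $\sigma_v$ parametrizes it isometrically on $\mathbb R\times\{|f-e|<b\}$. As $e$ varies, these sets cover $\mathbb R\times\{|f|<b+y_1\}$. So $\nabla d\sigma_v=0$ there, and $\omega(v)\ge b+y_1$. This contradicts $v\in\Omega$. ∎

## 7. Proof of Theorem B

Assume now that $M$ has rank one.

**Lemma 7.1.** Let $v\in SX$. Let $u$ be regular and forward recurrent in $SM$, with $-u\ne w(v,\pi u)$. Then the vectors $w(v,\gamma_u(t))$, $t\ge0$, accumulate at $u$ in $SM$.

*Proof.* Write $\gamma=\gamma_u$, and use polar coordinates centred at $\gamma_v(-T)$. The function $\langle N,\dot\gamma\rangle$ takes values in $[-1,1]$ and has derivative $\langle U\dot\gamma,\dot\gamma\rangle\ge0$. So this derivative has integral at most $2$.

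Let $Y$ be a radially parallel unit field. The function $\langle UY,Y\rangle$ is nonnegative, with bounded second radial derivative on $\{r\ge1\}$. Its first radial derivative is therefore $O(\langle UY,Y\rangle^{1/2})$ on $\{r\ge2\}$. By (2.2), on that set
$$|UY|^2+\langle R(Y,N)N,Y\rangle^2\le C\langle UY,Y\rangle .$$

Take $Y=\dot\gamma$ at each point of $\gamma$, and let $T\to\infty$. The field $Z(t)=w(v,\gamma(t))$ then satisfies
$$\int_{\mathbb R}\big(|Z'|^2+\langle R(Z,\dot\gamma)\dot\gamma,Z\rangle^2\big)\,dt<\infty,$$
and $\langle Z,\dot\gamma\rangle$ is nondecreasing.

Choose $t_j\to\infty$ with $\varphi_{t_j}u\to u$ in $SM$. A subsequence of $Z(t_j+\cdot)$ converges to a parallel unit field $Z_\infty$ along $\gamma$, with $\langle R(Z_\infty,\dot\gamma)\dot\gamma,Z_\infty\rangle=0$.

The index form on compactly supported fields is nonnegative. Its value on $\chi Z_\infty$ is $\int\chi'^2$, which tends to zero for slowly varying cutoffs $\chi$. By Cauchy–Schwarz, $Z_\infty$ is index-orthogonal to every compactly supported field, so it is a Jacobi field. Since $u$ is regular, $Z_\infty=\pm\dot\gamma$. The sign is $+$ because $\langle Z(0),u\rangle>-1$. ∎

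For fixed $v$, almost every regular $u$ satisfies the hypotheses. In particular,
$$\mathcal R(v)=\{p\in X:w(v,p)\text{ is regular}\}$$
is nonempty for every $v$.

### The singular set is null

Suppose $\mu(K)>0$ for some $k\ge2$. Write $F(v)=\exp\mathcal F(v)$. Apply Lemma 6.2 with $\Omega=\{\omega=\infty\}$, and exhaust $K$ by uniform sets. By Theorem A, for almost every $v\in K$ and all $p$ near $\pi v$, the vector $w(v,p)$ is tangent to a $k$-flat. It also lies in $\mathcal U$, so that flat is $F_p=\exp\mathcal E(w(v,p))$.

Let $p$ range over a small open $(n-k)$-disc $D$ through $\pi v$, orthogonal there to $\mathcal F(v)$. We claim that the flats $F_p$ are disjoint.

For $q\in F_p$, the vector $w(v,q)$ is the parallel translate of $w(v,p)$ in $F_p$. So if $F_p$ meets $F_{p'}$, the geodesics of $w(v,p)$ and $w(v,p')$ stay at bounded distance for all time. By (G3), $\exp_p^{-1}p'\in\mathcal E(w(v,p))$. For small $D$, chords of $D$ are almost orthogonal to this space. Hence $p=p'$.

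Using a frame of $\mathcal E$, we get a continuous injection $D\times\mathbb R^k\to X$ with image $\bigcup_pF_p$. By invariance of domain, the image is open. It contains $F(v)$ and misses $\mathcal R(v)$.

For $b,\delta>0$, let $K(b,\delta)$ be the closed set of $v\in K$ for which no $p\in\mathcal R(v)$ satisfies both $d(p,\pi v)<b$ and $d(p,F(v))<\delta$. We have shown that $\bigcup_\delta K(b,\delta)$ has full measure in $K$ for each $b$. By Poincaré recurrence, we can choose $v\in K$ such that, for each integer $b$, its backward orbit returns to some $K(b,\delta)$ at arbitrarily large times.

Take $p\in\mathcal R(v)$, put $w=w(v,p)$, and choose an integer $b>\sup_{t\le0}d(\gamma_w(t),\gamma_v(t))$. Let $v_j=\varphi_{-t_j}v\in K(b,\delta)$, with $t_j\to\infty$. Then $p_j=\gamma_w(-t_j)$ lies in $\mathcal R(v_j)$.

After applying deck transformations and passing to a subsequence, $v_j$ and $\varphi_{-t_j}w$ converge. The limit geodesics stay at bounded distance for all time. By (G3) and continuity of $\mathcal F$ on $K$, we get $d(p_j,F(v_j))\to0$. This contradicts $v_j\in K(b,\delta)$. So the singular set is null.

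### Ergodicity

Let $f\in C_c(SM)$. Its forward and backward time averages $f^\pm$ agree almost everywhere. It suffices to show that they are almost everywhere constant.

*Step 1: joining rays near a regular vector.* Let $u_0$ be regular, and take $K$ and $y_0$ around $u_0$, with $k=1$. Put $\delta=y_0/100$. There is a neighbourhood $O\subset K$ of $u_0$, lifted to $SX$, such that
$$[\gamma_u(-s),\gamma_v(s')]\text{ meets }B(\pi u_0,\delta)\qquad(u,v\in O,\ s,s'\ge0).$$

This is the standard argument of [Ba, III.3.1]. If it failed for vectors tending to $u_0$, we could shrink $s,s'$ until the segments had distance exactly $\delta$ from $\pi u_0$. By (2.1), each end of a limit segment would lie on, or be asymptotic to, the corresponding half of $\gamma_{u_0}$. By (G2), (G3) and regularity, the limit would pass through $\pi u_0$, a contradiction.

We also take $\pi O\subset B(\pi u_0,\delta)$.

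*Step 2: $f^+$ is almost everywhere constant on $O$.* Otherwise there are $a\in\mathbb R$ and uniform sets $G_\pm\subset O$ of positive measure, with $f^+>a$ on $G_+$ and $f^-<a$ on $G_-$. Choose points $x_\pm$ such that $G_\pm\cap S_{x_\pm}X$ has positive spherical measure. Put
$$Q_\pm=\{\gamma_v(\pm s):v\in G_\pm\cap S_{x_\pm}X,\ T\le s\le T+1\}.$$
The integrals $\int_{Q_\pm}\rho(x_\pm,\cdot)\,d\mathrm{vol}$ are positive and independent of $T$.

For $p_\pm\in Q_\pm$, choose $z\in[p_-,p_+]\cap B(\pi u_0,\delta)$. Let $U_\pm$ be the Hessians of $d(p_\pm,\cdot)$ at $z$, restricted to the normal space of the segment. The Wronskian of the Jacobi tensors vanishing at $p_-$ and at $p_+$ is constant. Evaluating it at $z$ and at $p_+$ gives
$$\rho(p_-,p_+)=\frac{\rho(p_-,z)\,\rho(p_+,z)}{\det(U_-+U_+)}.$$
By Lemma 6.1(b), this is at least $c\,\rho(x_-,p_-)\,\rho(x_+,p_+)$.

Under $(w,t)\mapsto(\pi w,\gamma_w(t))$, Liouville measure times $dt$ becomes a constant multiple of $\rho(p_-,p_+)\,dp_-\,dp_+$. Our segments have length $2T+O(1)$. So their initial vectors form a set of measure at least $c>0$ in $SX$. Its image $W_T$ under $\varphi_T$ has the same measure and lies in a fixed compact set. Hence the vectors lying in $W_T$ for infinitely many integers $T$ form a set of positive measure.

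Let $w$ be such a vector. By Lemma 6.1(a) and compactness of $G_\pm$, its forward orbit converges exponentially to a time shift of the orbit of some vector in $G_+$. Its backward orbit does the same for some vector in $G_-$. So $f^+(w)>a>f^-(w)$ on a set of positive measure, a contradiction.

*Step 3: the local constants agree.* Let $O_1,O_2$ be two open neighbourhoods as above. Choose a backward recurrent $v\in O_1$. Lemma 7.1 gives $w\in O_2$ that is backward asymptotic to $v$, for suitable lifts.

Take $t_j\to\infty$ with $\varphi_{-t_j}v\to v$. By (G3) and regularity, a subsequence of $\varphi_{-t_j}w$ converges to a point on the orbit of $v$. So $\varphi_tO_2\cap O_1$ is a nonempty open set for some $t$, and the two constants are equal.

The regular set has full measure, so $f^+$ is almost everywhere constant. Hence the flow is ergodic.

### The Bernoulli property

Let $M$ be closed. By (E) with $k=1$, all Lyapunov exponents transverse to the flow are nonzero almost everywhere. A smooth contact flow on a closed manifold is Bernoulli on each positive-measure ergodic component on which the transverse exponents are nonzero [KB, Theorem 3.6]. This completes the proof of Theorem B. ∎
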